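\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Orbifold Limits and Volume Growth without a Non-Collapsing Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Compactness theorems for Riemannian metrics, beginning with that of Cheeger and Gromov, combine a bound on the curvature tensor $R$ with a hypothesis which prevents collapse. Under the scale-invariant curvature bound in
\begin{equation}\tag{1.1}
\vol M=1,\qquad \int_M|R|^{n/2}\,dV\le\Lambda ,
\end{equation}
the limits need not be manifolds. Non-collapsed Einstein metrics, for instance, may degenerate to orbifolds [An1], [BKN]. Anderson [An2, Theorem 1.1] proved orbifold compactness for general metrics on closed $n$-manifolds, $n\ge3$, which satisfy (1.1) and two further hypotheses. One is the non-collapse condition
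\begin{equation}\tag{1.2}
\vol B_x(r)\ge\nu_0r^n\qquad (x\in M,\ r\le1).
\end{equation}
The other is the small curvature estimate
\begin{equation}\tag{1.3}
\sup_{B_x(r/2)}|R|\le\Big(\frac{C_0}{\vol B_x(r)}\int_{B_x(r)}|R|^{n/2}\Big)^{2/n}
\quad\text{whenever}\quad \|R\|_{L^{n/2}(B_x(r))}\le\delta_0 .
\end{equation}
The main step in his proof is an upper bound for the volume of balls.

Tian and Viaclovsky [TV1], [TV2] proved such results for critical metrics on 4-manifolds, assuming a Sobolev inequality, or non-collapse and a bound on $b_1$. More recent work avoids (1.3). Jiang and Wei [JW] treat non-collapsed manifolds with a lower Ricci bound. Lee and Lee [LL] assume a Sobolev inequality and an upper volume bound, and show that limits are manifolds off a finite set. Huang and Peng [HP] derive the upper volume bound from the Sobolev inequality when the curvature integral is small. All of these hypotheses imply (1.2). Collapse has been studied for Einstein 4-manifolds [CT], and under $L^p$ curvature bounds with $p>n/2$, cf.\ [Ya], [Sc].

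In this paper we drop both (1.2) and (1.3). We describe the limits under (1.1) alone, and determine exactly how far (1.2) can be weakened if the whole limit is to be an orbifold. Manifolds are connected and without boundary, and $n\ge3$.

\medskip\noindent
{\bf Definition.} An \emph{orbifold} $V$ is a smooth manifold $V_0$ together with a closed discrete set of singular points. Each singular point has a neighborhood consisting of finitely many cones $C(S^{n-1}/\Gamma)$ on spherical space forms, joined at their vertices. The groups $\Gamma\subset O(n)$ may be trivial.

Suppose $(M_i,g_i)\to(X,d,m)$ in the measured Gromov--Hausdorff topology. An open set $V\subset X$ is an \emph{orbifold limit} if it is an orbifold with the following two properties.
\begin{itemize}
\item Compact subsets of $V_0$ have smooth embeddings $F_i$ into $M_i$, for $i$ large, with $F_i(x)\to x$ uniformly.
\item The tangent cone at each point of $V$ is unique. It is ${\mathbb R}^n$ at points of $V_0$, and a finite union of flat cones $C(S^{n-1}/\Gamma)$ at singular points.
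\end{itemize}
A point $x\in X$ is \emph{non-collapsed} if there is $b>0$ such that $m(B_y(r))\ge br^n$ for all $y\in B_x(b)$ and $r\le b$.

\begin{theorem}
Let $(M_i,g_i)$ be closed $n$-manifolds which satisfy (1.1) and converge in the measured Gromov--Hausdorff topology to a compact space $(X,d,m)$. Let $V\subset X$ be the open set of non-collapsed points.

(i) $m(X\setminus V)=0$, and $V$ is an orbifold limit of a subsequence.

(ii) With the sum taken over all cones at all singular points of $V$,
\[
\sum\frac1{|\Gamma|}\le C(n)(1+\Lambda),\qquad\text{and}\qquad m(B_x(r))\le C(n)(1+\Lambda)r^n\ \text{ for all }x,r .
\]

(iii) If (1.3) also holds, then off finitely many points the convergence on $V$ is in $C^{1,\alpha}$ and weak $L^{2,p}$, for all $\alpha<1$, $p<\infty$. At the exceptional points the limit metric extends continuously in a local uniformization of each cone.
\end{theorem}

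Under (1.2), convergent subsequences exist, $V=X$, and $|\Gamma|\le C(n)/\nu_0$. Thus Theorem 1.1 contains Anderson's theorem, and it shows that the number of cones grows at most linearly in $\Lambda$.

For a non-decreasing function $\nu:(0,1]\to(0,\infty)$, let ${\mathcal M}(\Lambda,\nu)$ be the class of closed $n$-manifolds which satisfy (1.1) and
\[
\vol B_x(r)\ge\nu(r)\,r^n\qquad(x\in M,\ r\le1).
\]
By Gromov's criterion, this class is precompact in the measured Gromov--Hausdorff topology. The optimal condition on $\nu$ depends on the parity of the dimension.

\begin{theorem}
Suppose that
\begin{equation}\tag{1.4}
n\text{ is odd and }\int_0^1\nu(r)\frac{dr}r=\infty,\qquad\text{or}\qquad n\text{ is even and }\lim_{r\to0}\nu(r)>0 .
\end{equation}
Then ${\mathcal M}(\Lambda,\nu)$ is orbifold precompact for every $\Lambda$, that is, $V=X$ for every limit. If (1.4) fails, then for some $\Lambda$ and $c>0$ the class ${\mathcal M}(\Lambda,c\nu)$ has a limit which is not homeomorphic to an orbifold.
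\end{theorem}

For example, in odd dimensions (1.2) may be replaced by $\vol B_x(r)\ge\nu_0r^n/\log(2/r)$, and no higher power of the logarithm is allowed.

Both results rest on a decomposition of an arbitrary manifold into conical necks and a remainder whose size is controlled by the curvature integral. The same decomposition gives the upper volume bound with no hypothesis at all.

\begin{theorem}
For every complete Riemannian $n$-manifold, every point $x$ and every $r>0$,
\begin{equation}\tag{1.5}
\vol B_x(r)\le C(n)\,r^n\Big(1+\int_{B_x(2r)}|R|^{n/2}\,dV\Big).
\end{equation}
\end{theorem}

For surfaces this goes back to Fiala and Hartman [Ha]. In higher dimensions it removes the non-collapse and small curvature hypotheses from the volume estimate of [An2, Theorem 1.2]. The linear dependence is optimal, as one sees from a connected sum of $k$ copies of ${\mathbb R}^n$. Carron [Ca] obtained volume growth $r^n(\log r)^{n/2-1}$ from integral bounds on the negative part of the Ricci curvature. He also showed that the logarithm is needed if only the negative part of the sectional curvature is controlled, so (1.5) requires a two-sided bound. We do not know whether $|R|$ can be replaced by $|Ric|$ when $n\ge4$, and we make no claim about the topology of $X\setminus V$.

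The underlying geometric idea is Anderson's [An2, \S2.2]: each piece of a distance sphere either loses volume ratio, or closes up to a spherical space form. We turn this alternative into an integral inequality which is insensitive to collapse. Hypothesis (1.3) is replaced by a Ricci flow which is stopped wherever it meets curvature. The flow is built by the restarting method of Hochard [Ho] and Simon--Topping [ST]. For smoothing under small $L^{n/2}$ curvature in the non-collapsed setting, see [CCL], [LL].

Theorems 1.1 and 1.3 and the positive part of Theorem 1.2 are proved in \S2. The counterexamples, and an application to 4-manifolds, are given in \S3.

\section{Orbifold Limits and the Volume Estimate.}

Constants $C,c>0$ depend only on $n$, unless other arguments are shown. We write $\mu_g=|R_g|^{n/2}dV_g$. Standard comparison geometry, Shi's local derivative estimates and the local Cheeger--Gromov compactness theorem are used freely.

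\medskip

{\bf \S2.1.} We begin with a local estimate for the Ricci flow which needs neither a Sobolev inequality nor a lower volume bound. Related cutoff, volume and distance arguments for non-collapsed flows appear in [St] and [HP, \S\S2--3].

\begin{lemma}
There are $a,\beta\in(0,1)$, depending only on $n$, such that the following holds for $L\ge L(n)$. Let $g(t)$, $0\le t\le1$, be a smooth Ricci flow on a manifold $N$. Let $D(\rho)$ be the $g(1)$-ball of radius $\rho$ about $x$, and put ${\mathcal V}=\vol_{g(1)}D(1)$. Suppose that $D(L)\Subset N$, that $|R|\le a/t$ on $D(L)$, and that
\[
\mu_{g(0)}(D(L))\le e^{-L}{\mathcal V}.
\]
Then, with $\eta=Ce^{-\beta L}$:

(a) $|\nabla^jR|\le\eta$ on $D(2)\times[\frac14,1]$, for $j\le6$;

(b) $|\vol_{g(0)}E-\vol_{g(1)}E|\le\eta{\mathcal V}$ for Borel sets $E\subset D(2)$;

(c) $|d_{g(0)}(x,y)-d_{g(1)}(x,y)|\le\eta$ whenever one of the two distances is at most $1$.
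\end{lemma}

\begin{proof}
Put $w=|R|$ and $\gamma=1/(100n)$. For $a$ small, the flow equation and the Bishop--Gromov inequality give
\begin{equation}\tag{2.1}
t^\gamma g(1)\le g(t)\le t^{-\gamma}g(1)\ \text{ on }D(L),\qquad \vol_{g(1)}D(L)\le Ce^L{\mathcal V}.
\end{equation}

{\bf Step 1.} We claim that, for all $\lambda>0$ and $t\in[0,1]$,
\begin{equation}\tag{2.2}
\vol_{g(t)}\{y\in D(5):w(y,t)>\lambda\}\le Ce^{-L}{\mathcal V}\lambda^{-n/2}.
\end{equation}
Let $l=n+2$, $\zeta=(e^{-d_{g(1)}(x,\cdot)/l}-e^{-L/l})_+$ and $\phi=\zeta^l$. Then $|\nabla\phi|_{g(1)}\le\phi+e^{-L/l}\zeta^{l-1}$. Distinguishing whether or not $\zeta\ge t^{1/4}e^{-L/l}$, we get
\[
|\nabla\phi|^2_{g(t)}\le Ct^{-\gamma}\big(t^{-1/2}\phi^2+t^{(n+1)/2}e^{-2L}\big).
\]
Put $q=\frac n2-\frac14>1$, and
\[
I_\lambda(t)=\int\phi^2(w-\lambda)_+^q\,dV_{g(t)},\qquad Q=\sup_{\lambda>0,\ 0\le t\le1}\lambda^{1/4}I_\lambda(t)<\infty .
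\]
Since $(\partial_t-\Delta)w\le Cw^2$ where $w>0$, integration by parts gives
\[
I_\lambda'\le C\int|\nabla\phi|^2(w-\lambda)_+^q+C\int_{w>\lambda}\phi^2w^{q+1}.
\]
We have $\lambda^{1/4}(w-\lambda)_+^q\le w^{n/2}\le t^{-n/2}$. So by (2.1), the first term is at most $Ct^{-3/4}I_\lambda+C\lambda^{-1/4}e^{-L}{\mathcal V}$.

For the second term, the definition of $Q$ gives
\[
\int_{w>\sigma}\phi^2\le(\sigma/2)^{-q}I_{\sigma/2}\le CQ\sigma^{-n/2}\qquad\text{for all }\sigma>0 .
\]
As $w\le a/t$, it follows that
\[
\int\phi^2w^{q+1}\le CQ\int_0^{a/t}\sigma^{-1/4}d\sigma\le CQ(a/t)^{3/4}.
\]
Moreover, the second term vanishes once $t\ge a/\lambda$. Its time integral is therefore at most $CaQ\lambda^{-1/4}$.

Now $\lambda^{1/4}I_\lambda(0)\le e^{-L}{\mathcal V}$, so Gronwall's inequality yields $Q\le Ce^{-L}{\mathcal V}+CaQ$. Here $C$ is independent of $a$, and we fix $a$ with $Ca\le\frac12$. Since $\phi\ge c$ on $D(5)$, (2.2) follows.

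{\bf Step 2.} By (2.2), $\int_Ew\,dV_{g(t)}\le C(e^{-L}{\mathcal V})^{2/n}(\vol_{g(t)}E)^{1-2/n}$. Hence
\[
\Big|\frac d{dt}(\vol_{g(t)}E)^{2/n}\Big|\le C(e^{-L}{\mathcal V})^{2/n},
\]
which proves (b).

Shi's estimates give $|\nabla^jR|\le C(j)t^{-1-j/2}$ on $D(4)$. So if $y\in D(3)$ and $t\,w(y,t)\ge\sigma$, then $w>\sigma/2t$ on the $g(t)$-ball of radius $c\sigma\sqrt t$ about $y$. By (2.1) and Bishop--Gromov, this ball has volume at least $c\sigma^nt^{n/2+n\gamma}{\mathcal V}$. By (2.2), a $\sqrt t$-separated set of such points $y$ has at most
\begin{equation}\tag{2.3}
Ce^{-L}\sigma^{-3n/2}t^{-1/100}
\end{equation}
elements. In particular $w\le Ce^{-2L/3n}$ on $D(3)\times[\frac14,1]$. Interpolation with Shi's estimates gives (a).

Finally, let $Y$ be a non-empty closed set containing $N\setminus D(2)$, and put $\ell(t)=d_{g(t)}(x,Y)$. For almost every $t$, $|\ell'|\le C\int w$, where the integral is along a shortest geodesic from $x$ to $Y$. Take $\sigma=(e^{-L}t)^{1/6n}$. The part of the geodesic where $tw\ge\sigma$ is covered by arcs of length $2\sqrt t$, whose number is bounded by (2.3). Thus
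\[
|\ell'|\le Ce^{-L/6n}\big(t^{1/6n-1}\ell+t^{-4/5}\big).
\]
Since $\ell(1)\le2$, we get $|\ell(0)-\ell(1)|\le\eta$. Applying this to $Y=N\setminus D(2)$, if it is non-empty, and to $Y=\{y\}\cup(N\setminus D(2))$ proves (c).
\end{proof}

{\bf \S2.2.} We next replace an arbitrary metric by one whose curvature is small at a variable scale $u$.

Let $(M,h)$ be closed, and let $u>0$ be 1-Lipschitz. We write $\hat d$ and $\hat m=u^{-n}dV_h$ for the distance and volume of $u^{-2}h$. The balls and neighborhoods for $\hat d$ are denoted by $\hat B_x(\rho)$ and $N_\rho(E)$. Note that $\log u$ is 1-Lipschitz for $\hat d$.

If $|R_h|\le u^{-2}$, then Bishop--Gromov and a chain argument give
\[
\hat m(\hat B_x(\rho))\le C(\rho,\rho')\,\hat m(\hat B_x(\rho')),\qquad \hat m(\hat B_x(1))\le C .
\]
Taking a maximal $2\rho'$-separated subset of $E$, one obtains the following \emph{covering principle}. If a measure $\omega$ satisfies $\omega(\hat B_x(\rho'))\ge\hat m(\hat B_x(\rho'))$ for all $x\in E$, then
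\begin{equation}\tag{2.4}
\hat m(N_\rho(E))\le C(\rho,\rho')\,\omega(N_{\rho'}(E)).
\end{equation}
In particular, $\hat m(N_\rho(E))\le C(\rho)\hat m(N_1(E))$ for every $E$.

\begin{proposition}
For each $\delta\in(0,\frac1{100})$ there is $K=K(n,\delta)$ with the following property. Let $(M,g)$ be closed, $o\in M$ and $s>0$. Then there are a smooth metric $h$, a compact set $Z$, and a positive function $u$ which is 1-Lipschitz for $h$, such that:

(a) for each $x$ there is $y\in Z$ with $u(x)=u(y)+d_h(x,y)$, and $u(o)\le Cs$;

(b) $|\nabla^jR_h|\le\delta u^{-2-j}$ for $j\le4$;

(c) $|d_g(x,y)-d_h(x,y)|\le\delta\,(d_h(x,y)+u(x))$ for all $x,y$, and $|\vol_gE-\vol_hE|\le\delta\vol_hN_1(E)$ for all Borel sets $E$;

(d) $\hat m(N_1(E))\le K\big(1+\mu_g(N_K(E))\big)$ for all $E\subset Z$.
\end{proposition}

\begin{proof}
We use the following consequence of theorems of Hochard and Shi [LT, Proposition 4.2]. If $(N,g')$ is a possibly incomplete manifold with $|R|\le\rho^{-2}$, then there is a Ricci flow on $N\times[0,c\rho^2]$ with $|R|\le C\rho^{-2}$, whose initial metric equals $g'$ on $\{x:B_x(\rho)\Subset N\}$.

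{\bf Step 1. (The stopped flow).} Let $L$ be large, depending on $n$ and $\delta$, and let $\eta$ be as in Lemma 2.1. Put $r_k=2^kr_0$ and $t_k=r_k^2$, where $Lr_{k_0}=s$ for some $k_0\ge1$. Take $r_0$ so small that the Ricci flow from $g$ exists on $M\times[0,t_0]$, stays within a factor $1+\eta$ of $g$, and satisfies $|\nabla^jR|\le\eta r_0^{-2-j}$ for $j\le6$. Put $U_0=M$. Balls for $g(t_k)$ will be written $B^k_x(r)$.

Suppose the flow is defined on $U_k\times[0,t_k]$, with $|R|\le a/t$, and with $|R|\le\eta/t_k$ at time $t_k$. Apply the quoted result to $(U_k,g(t_k))$ with $\rho=C_1r_k$, where $C_1=C_1(n)$ is large. This continues the flow to time $t_{k+1}$, with $|R|\le a/t$, at all points whose $g(t_k)$-distance from $\partial U_k$ exceeds $\rho$.

Let $U_k'\subset U_k$ be the set where this distance exceeds $8Lr_k$. For $x\in U_k'$, the ball $B^{k+1}_x(Lr_{k+1})$ is compactly contained in the domain of the continued flow. Let $Z_{k+1}$ be the closure of the set of $x\in U_k'$ with
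\begin{equation}\tag{2.5}
r_{k+1}^n\,\mu_g\big(B_x^{k+1}(Lr_{k+1})\big)>e^{-L}\vol_{g(t_{k+1})}B_x^{k+1}(r_{k+1}).
\end{equation}
If $k+1=k_0$ and $o\in U_k'$, add $o$ to $Z_{k+1}$. Put $U_{k+1}=U_k'\setminus Z_{k+1}$.

After rescaling by $r_{k+1}$, Lemma 2.1 applies at every point of $U_{k+1}$. So the induction continues. Since $o\notin U_{k_0}$ and $g(t_k)\le4^{k\gamma}g(t_0)$, the set $U_k$ is empty for $k$ large.

{\bf Step 2. (The metric and the scale).} For $k\ge1$, choose a smooth function $0\le\psi_k\le1$, equal to $1$ on $U_{k+1}$ and supported in its $r_k$-neighborhood, with $|\nabla^j\psi_k|\le Cr_k^{-j}$ for $j\le6$. These conditions refer to $g(t_k)$, and $\psi_k$ is obtained by mollifying a cutoff with the exponential map. Set
\[
h=g(t_0)+\sum_{k\ge1}\psi_k\,\big(g(t_k)-g(t_{k-1})\big),\qquad Z=\bigcup_jZ_j,\qquad u(x)=\min_{j,\ y\in Z_j}\big(Lr_j+d_h(x,y)\big).
\]
By Lemma 2.1(a), $g(t_k)-g(t_{k-1})$ is $O(\eta)$ in $C^6$ at the scale $r_k$, on $B_x^k(2r_k)$ for each $x\in U_k$. Hence, for $x\in U_k\setminus U_{k+1}$,
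\begin{equation}\tag{2.6}
h=(1+O(\eta))\,g(t_k)\ \text{ on }B^k_x(2r_k),\qquad |\nabla^jR_h|(x)\le C\eta\,r_k^{-2-j}\quad(j\le4).
\end{equation}
We claim that
\begin{equation}\tag{2.7}
Lr_k\le u\le CLr_k\quad\text{on }U_k\setminus U_{k+1}.
\end{equation}
A path from $U_k$ to $Z_j$, with $j<k$, crosses $U_{k-1}\setminus U'_{k-1}$, and so has $h$-length at least $Lr_k$. This gives the lower bound. A point of $U_k\setminus U_{k+1}$ either lies in $Z_{k+1}$, or is within $h$-distance $16Lr_k$ of $\partial U_k\subset U_{k-1}\setminus U_k$. The upper bound follows by induction on $k$.

Now (a) is clear. Since $\eta L^6\to0$ as $L\to\infty$, (2.6) and (2.7) give (b).

{\bf Step 3. (Comparison with $g$).} Let $z\in U_k\setminus U_{k+1}$. By (2.6) and Lemma 2.1(c), $|d_g-d_h|(z,z')\le C\eta r_k$ whenever one of the two distances is at most $r_k/2$. Take a minimizing geodesic from $x$ to $y$, for either metric. Cut it into consecutive arcs of length $r_k/2$, where $k$ is determined by the initial point of the arc, and a last shorter arc. The full arcs give a multiplicative error $1+C\eta$. The last arc, starting at $z$, gives an error at most $C\eta u(z)\le C\eta(u(x)+d_h(x,z))$. This proves the distance estimate in (c).

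For the volume estimate, cover $E$ by balls $B^k_z(r_k)$, $z\in E$, with bounded overlap, and use (2.6) and Lemma 2.1(b).

Finally, let $y$ satisfy (2.5). The ball $B_y^{k+1}(Lr_{k+1})$ lies in $U_k\setminus U_{k+2}$. There $h$ is comparable to $g(t_{k+1})$, and $u$ is comparable to $Lr_k$. Hence $\hat m(\hat B_y(1))\le C(L)\mu_g(\hat B_y(C))$. After increasing the constants, this holds at all points of $Z\setminus\{o\}$. Since $\hat m(\hat B_o(1))\le C$, (d) follows from (2.4).
\end{proof}

{\bf \S2.3.} In this subsection $(h,u,Z)$ is as in Proposition 2.2, and derivatives are taken with respect to $h$.

Call a minimizing geodesic from $x$ to the point $y$ of Proposition 2.2(a) \emph{descending}. Along it $u$ decreases at unit rate, and its $\hat d$-length is $\log(u(x)/u(y))$. In particular $|\nabla u|=1$ almost everywhere off $Z$. Put
\[
L_0=\log(1/\delta),\qquad O=\{\hat d(\cdot,Z)>L_0\}.
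\]
For $x\in O$, a descending geodesic has length $\ell\ge(1-\delta)u(x)$. At distance $\sigma$ from $y$ along it, the sectional curvatures are at least $-\delta/\sigma^2$. Apply the second variation formula to $(\sigma/\ell)^\alpha$ times a parallel field, where $\alpha(\alpha-1)=\delta$ and $1<\alpha\le1+\delta$. This gives, in the support sense,
\begin{equation}\tag{2.8}
\nabla^2(u^2/2)\le(1+3\delta)h\quad\text{on }O .
\end{equation}
So $u^2$ is semiconcave on $O$, and
\[
\omega=u^{-n}\big(n(1+3\delta)-\Delta(u^2/2)\big)dV_h=3n\delta\,\hat m-\operatorname{div}(u^{1-n}\nabla u)\,dV_h
\]
is a non-negative measure there. It records the loss of volume ratio. For Lipschitz functions $\phi$ with compact support in $O$,
\begin{equation}\tag{2.9}
\int\phi\,d\omega=3n\delta\int\phi\,d\hat m+\int u\langle\nabla\phi,\nabla u\rangle\,d\hat m .
\end{equation}

We also need a smoothing of $u$. Fix a smooth function $\chi\ge0$, which is a positive constant near $0$ and vanishes on $[\frac1{100},\infty)$. With $\tilde u=u\circ\exp_x$, set
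\[
v(x)=c_0\int_{\{\xi\in T_xM:\ |\xi|<u(x)/2\}}\chi\big(|\xi|/\tilde u(\xi)\big)\,\tilde u(\xi)^{1-n}\,dV_{\exp_x^*h}(\xi).
\]
On the local cover given by $\exp_x$, near the origin, $v$ lifts to
\begin{equation}\tag{2.10}
z\mapsto c_0\int\chi\big(d(z,z')/\tilde u(z')\big)\,\tilde u(z')^{1-n}\,dV(z').
\end{equation}
Thus $v$ is smooth. If the metric is Euclidean and $u=|z-z_0|$, then $v$ is a multiple of $u$, by symmetry and scaling. We choose $c_0$ so that $v=u$ in this case.

Let $G_\epsilon$ be the largest open subset of $O$ on which
\[
|v/u-1|\le\epsilon,\qquad|\nabla v-\nabla u|\le\epsilon\ \text{ a.e.},\qquad|\nabla^2(v^2/2)-h|\le\epsilon .
\]

\begin{lemma}
For each $\epsilon>0$ there is $c(\epsilon)>0$ with the following property. If $\delta\le c(\epsilon)$, $\hat B_x(\frac18)\subset O$ and $\omega(\hat B_x(\frac18))\le c(\epsilon)\,\hat m(\hat B_x(\frac18))$, then $x\in G_\epsilon$.
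\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples in which $\delta$ and the ratio of the two measures tend to $0$. Scale so that $u(x)=1$, and pull back by $\exp_x$ to the ball of radius $\frac12$. The metrics converge in $C^3$ to the Euclidean metric.

Let $D$ be the concentric ball of radius $\frac1{10}$. Its image lies in $\hat B_x(\frac18)$. If some point has $N$ preimages in $D$, then by lifting geodesics, every point of $B_x(\frac1{10})$ has at least $N$ preimages in the ball of radius $\frac3{10}$. Hence $N\le C/\vol B_x(\frac1{10})$. It follows that the pull-back of $\omega$ to $D$ tends to zero.

A subsequence of the lifts $\tilde u$ converges uniformly to a function $u_\infty$. By (2.8), $u_\infty^2-|z|^2$ is concave on $D$. Its Laplacian vanishes, so it is affine. Uniformly semiconcave functions which converge to a smooth function have locally uniformly convergent gradients. Thus $|\nabla u_\infty|=1$, and so $u_\infty=|z-z_0|$ with $|z_0|=1$. By (2.10), the lifts of $v$ converge to $u_\infty$ in $C^2$ near the origin. Hence $x\in G_\epsilon$ eventually, a contradiction.
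\end{proof}

Let $\delta\le\epsilon\le\epsilon_0$, with $\epsilon_0=\epsilon_0(n)$ small. By the Gauss equation, the level sets of $v$ in $G_\epsilon$ have sectional curvatures $(1+O(\epsilon))v^{-2}$. A compact component of a level set, contained in $G_\epsilon$, will be called a \emph{leaf}. By Myers' argument, leaves have $\hat d$-diameter at most $4$, and $x$ lies on a leaf whenever $\hat B_x(5)\subset G_\epsilon$.

A leaf $\Sigma$ is strictly $\frac14$-pinched. So it is diffeomorphic to a space form $S^{n-1}/\Gamma$, by [BS], or by Gauss--Bonnet if $n=3$. By Klingenberg's estimate, its universal cover has injectivity radius at least $(1-C\epsilon)\pi v$. The Bishop and G\"unther inequalities on this cover give
\begin{equation}\tag{2.11}
\vol\Sigma=(1+O(\epsilon))\,F\,v^{n-1},\qquad F=\vol(S^{n-1})/|\Gamma| .
\end{equation}
The error here is relative to $F$, however large $\Gamma$ may be.

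A \emph{tube} is an open set $T\subset G_\epsilon$ on which $\tau=\log v$ is a proper submersion, with connected fibers, onto an interval. The length of the interval is the length of $T$. The fibers are leaves, with a common group $\Gamma_T$ and constant $F_T$. A \emph{neck} is a tube of length at least $2$. By (2.11) and the coarea formula, a unit slab $P=T\cap\{\tau_0<\tau<\tau_0+1\}$ satisfies
\begin{equation}\tag{2.12}
\hat m(P)=(1+O(\epsilon))F_T,\qquad\int_Pu\langle\nabla\tau,\nabla u\rangle\,d\hat m=(1+O(\epsilon))F_T .
\end{equation}
If $P\subset G_{\epsilon'}$ and $\delta\le\epsilon'\le\epsilon$, the errors are $O(\epsilon')$. Since $F_T$ is a topological quantity, no error accumulates along a tube, whatever its length.

The next result is the main estimate of the paper.

\begin{proposition}
For each $\epsilon\le\epsilon_0$ there are $\delta\le\epsilon$, $A\ge4$ and $K$, depending only on $n$ and $\epsilon$, with the following property. Let $(h,u,Z)$ be given by Proposition 2.2. Let $f$ be 1-Lipschitz for $h$, and put $\Omega=\{f\ge Au\}$. Then there are a compact set ${\mathcal B}\subset\Omega$ and disjoint necks $T\subset\Omega\setminus{\mathcal B}$, which cover $\Omega\setminus N_{20}({\mathcal B})$ and whose boundary leaves lie in $N_{10}({\mathcal B})$, such that
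\begin{equation}\tag{2.13}
\hat m(N_1({\mathcal B}))+\sum_T\frac1{|\Gamma_T|}\le K\big(1+\mu_g\{f\ge u\}\big).
\end{equation}
Moreover, for every $t>0$,
\begin{equation}\tag{2.14}
\hat m\big(N_1(\Omega\cap\{t\le u\le2t\})\big)\le K\big(1+\mu_g\{f\ge u\}\big).
\end{equation}
\end{proposition}

\begin{proof}
We shall choose constants $\epsilon'\le\epsilon$, $J$, $\delta$ and $A$, in this order.

{\bf Step 1. (The decomposition).} Put $\lambda=\log(f/Au)$ where $f>0$, and $\lambda=-\infty$ elsewhere. Where $\lambda\ge-\frac12$ we have $f/u\ge2$. So, almost everywhere in this set and off $Z$,
\begin{equation}\tag{2.15}
u|\nabla\lambda|\le2,\qquad u\langle\nabla\lambda,\nabla u\rangle\le-\tfrac12 .
\end{equation}
Likewise, $\lambda$ increases along descending geodesics in this set, at rate at least $\frac12$ in $\hat d$-arclength. Set
\[
{\mathcal B}=(\Omega\setminus G_\epsilon)\cup\{\lambda=0\},\qquad W=\hat m(N_1({\mathcal B}))<\infty .
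\]
If $x\in\Omega$ and $\hat d(x,{\mathcal B})\ge5$, then $\hat B_x(5)\subset\Omega\cap G_\epsilon$.

Consider the union of all leaves in $\Omega$ whose $\hat d$-distance from ${\mathcal B}$ exceeds $5$. A leaf has a product neighborhood foliated by leaves, and $v$ has no critical points in $G_\epsilon$. So this union is open, and its components are tubes. Only these tubes are considered below. They contain all points of $\Omega$ at distance more than $9$ from ${\mathcal B}$, and each is bounded by two leaves at distance exactly $5$ from ${\mathcal B}$.

Tubes of length less than $2$ lie in $N_{20}({\mathcal B})$, and so do the end slabs of the necks. By (2.12) and (2.4),
\begin{equation}\tag{2.16}
\sum_{\text{necks}}F_T\le CW .
\end{equation}
On the tubes $\lambda\ge\frac12$. Indeed, by (2.15), $\lambda$ decreases at rate at least $\frac13$ along gradient lines of $v$ in $\Omega\cap G_\epsilon$. So a point of a tube with $\lambda<\frac12$ would be within distance $2$ of $\{\lambda=0\}$.

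{\bf Step 2. (Cutting the long tubes).} Call a tube long if its length exceeds $2J+4$. In a long tube $T$, consider the stretch of length $J$ which begins one unit from a given end. Apply (2.9) to a function of $\tau$ which equals $1$ on the stretch and falls linearly to $0$ on the two adjacent unit slabs. If $\delta J\le1$, this shows that the stretch has $\omega$-measure at most $CF_T$. So it contains a block of length $3$ with $\omega$-measure at most $CF_T/J$.

For $x$ in the middle unit slab of this block, $\hat B_x(\frac18)$ lies in the block and has $\hat m$-measure at least $cF_T$. Choose $J$ large and $\delta$ small, in terms of $\epsilon'$. Then Lemma 2.3 shows that the middle slab lies in $G_{\epsilon'}$.

We thus have one such slab near each end of $T$. Let $\kappa$ be linear in $\tau$ on each of them, equal to $0$ between them, and equal to $1$ on the rest of $T$. Put $\kappa=1$ outside the long tubes. By (2.12), the two slabs contribute $-(1+O(\epsilon'))F_T$ and $(1+O(\epsilon'))F_T$ to the following integral. Hence, by (2.16),
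\begin{equation}\tag{2.17}
\int u\langle\nabla\kappa,\nabla u\rangle\,d\hat m\le C\epsilon'W .
\end{equation}

{\bf Step 3. (The integral inequality).} Define
\[
\vartheta=\min\big(1,(\lambda+\tfrac12)_+\big),\qquad\zeta=\min\big(1,(\hat d(\cdot,Z)-L_0-1)_+\big),\qquad\phi=\vartheta\zeta\kappa .
\]
Then $\phi$ has compact support in $O$, and $\vartheta=\zeta=1$ on all tubes.

A point with $\phi>0$ outside $\Omega$ reaches $\{\lambda=0\}$ within distance $1$ along a descending geodesic. A point with $\phi>0$ in $\Omega$ lies in $N_{2J+20}({\mathcal B})$. Thus $\int\phi\,d\hat m\le C(J)W$. Put
\[
Z^*=Z\cap N_{L_0+5}(\{\vartheta>0\}),\qquad H=\hat m(N_{L_0+5}(Z^*)).
\]
The term of (2.9) containing $\nabla\zeta$ is at most $H$. So (2.9), (2.15) and (2.17) give
\begin{equation}\tag{2.18}
\int\phi\,d\omega+\frac12\int_{|\lambda|<1/2}\zeta\kappa\,d\hat m\le\big(C(J)\delta+C\epsilon'\big)W+H .
\end{equation}

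Let $x\in{\mathcal B}$ with $\hat d(x,Z)\ge L_0+3$. On $\hat B_x(\frac18)$ we have $\zeta=\kappa=1$ and $\vartheta\ge\frac14$. If $\lambda(x)=0$, this ball lies in $\{|\lambda|<\frac12\}$. Otherwise $x\notin G_\epsilon$, and Lemma 2.3 bounds its $\omega$-measure from below. In either case, the ball contributes at least $c(\epsilon)\hat m(\hat B_x(\frac18))$ to the left side of (2.18), after decreasing $c(\epsilon)$. The unit balls about the remaining points of ${\mathcal B}$ lie in $N_{L_0+5}(Z^*)$. By (2.4),
\[
W\le C(\epsilon)\big(C(J)\delta+C\epsilon'\big)W+C(\epsilon)H .
\]
Choose $\epsilon'$, then $J$, then $\delta$, so that the coefficient of $W$ on the right is at most $\frac12$. Then $W\le2C(\epsilon)H$.

By Proposition 2.2(d), $H\le K(1+\mu_g(N_K(Z^*)))$, with $K$ independent of $A$. The function $\log(1+f/u)$ is 1-Lipschitz for $\hat d$ on $\{f\ge0\}$. So for $A$ large, $N_K(Z^*)\subset\{f\ge u\}$. Together with (2.16), this proves (2.13).

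Finally, $\Omega\cap\{t\le u\le2t\}$ is covered by $N_{20}({\mathcal B})$ and by one $\hat d$-ball of radius $6$, centered in $T$, for each neck $T$ that it meets. Such a ball has measure at most $CF_T$. This gives (2.14).
\end{proof}

{\bf \S2.4.} We can now prove the volume estimate.

\begin{proof}[Proof of Theorem 1.3]
Denote the center of the ball by $o$. By doubling a compact domain which contains $B_o(3r)$ and extending the metric, we may assume that the manifold is closed. Take $\epsilon=\epsilon_0$ and $\rho=r/8A$. Choose $s$ in Proposition 2.2 so that $u(o)\le\rho$, and put $f=\frac32r-d_h(o,\cdot)$. Let $E$ be the $h$-ball of radius $\frac54r$ about $o$. By Proposition 2.2(c), the $g$-balls satisfy
\[
B_o(r)\subset E,\qquad\{f\ge u\}\subset B_o(2r).
\]
Put $\Theta=1+\mu_g(B_o(2r))$.

The set $E\cap\{u\le\rho\}$ lies in $\Omega$. Summing (2.14) over the dyadic scales below $\rho$ gives
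\[
\vol_hN_1(E\cap\{u\le\rho\})\le Cr^n\Theta .
\]
From any other point of $E$, follow a minimizing $h$-geodesic towards $o$ until $u=\rho$. This arc has $\hat d$-length at most $10A$, and ends in $\Omega\cap\{u=\rho\}$. So (2.4) and (2.14) give $\hat m(N_1(E\cap\{u>\rho\}))\le C\Theta$. Since $u\le2r$ on $E$, we obtain $\vol_hN_1(E)\le Cr^n\Theta$. By Proposition 2.2(c), $\vol_gB_o(r)\le2\vol_hN_1(E)$.
\end{proof}

{\bf \S2.5.} We turn to the structure of limits. Subsequences are taken without further comment.

\begin{proof}[Proof of Theorem 1.1]
Fix $\epsilon\le\epsilon_0$. Apply Propositions 2.2 and 2.4 to $M_i$, with $s=1$, with $r_0\to0$ as $i\to\infty$, and with $f$ a constant so large that $\Omega=M_i$. We obtain $h_i,u_i,v_i,{\mathcal B}_i$, and drop the index when working in a single $M_i$. Constants $K$ depend on $n$ and $\epsilon$. By Proposition 2.2(a),(c), the $u_i$ are uniformly bounded. Proposition 2.2(c) and (2.14) also give
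\begin{equation}\tag{2.19}
\vol_g\{u\le t\}\le K(1+\Lambda)t^n,\qquad\vol_gB_x(u(x)/4)\le Cu(x)^n\,\hat m(\hat B_x(1)).
\end{equation}

{\bf Step 1. (Small scales).} If $x\in U_k\setminus U_{k+1}$, then Lemma 2.1 applies at $x$ at every scale $r_j$, $1\le j\le k$. This has two consequences. The first is that
\begin{equation}\tag{2.20}
d_{g_i}(x_i,y_i)\to0\quad\text{if and only if}\quad d_{h_i}(x_i,y_i)\to0 .
\end{equation}
If $u_i(x_i)\to0$, this follows from Proposition 2.2(c). If $u_i(x_i)$ is bounded below, apply Lemma 2.1(c) at an arbitrarily small fixed scale $r_j$. Then use (2.6), and the fact that lengths for $g(t_j)$ and $g(t_k)$ differ by a factor at most $(r_k/r_j)^\gamma$.

The second consequence is the following.
\begin{itemize}
\item[($*$)] For each $b>0$ there is $b'=b'(n,\epsilon,b)>0$ such that, if $\hat m(\hat B_x(1))\ge b$ and $r_1\le r\le b'u(x)$, then the $g$-ball $B_x(r)$ has volume at least $cr^n$, and is within Gromov--Hausdorff distance $\delta r$ of a Euclidean ball.
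\end{itemize}
To prove it, let $\iota_j$ be the injectivity radius of $g(t_j)$ at $x$. By [CGT], $\iota_k/r_k$ is bounded below in terms of $n,\epsilon,b$. We claim that
\[
\iota_{j-1}\ge\min(\tfrac23\iota_j,\tfrac12r_{j-1}).
\]
If not, there is a $g(t_{j-1})$-geodesic loop at $x$ of length $2\iota_{j-1}$. On $B^j_x(2r_j)$ the two metrics are almost flat, and agree up to a factor $1+C\eta$. So radial contraction for $g(t_j)$ shrinks the loop through loops of $g(t_{j-1})$-length less than $3\iota_{j-1}$. This homotopy lifts under the exponential map of $g(t_{j-1})$. That is impossible, since the lift of a geodesic loop is not closed.

Thus $\iota_j/r_j$ grows by a factor $\frac43$ at each step down, until it reaches $\frac12$, and it stays at least $\frac12$ from then on. At those scales $B^j_x(r_j/2)$ is almost Euclidean, and ($*$) follows from Lemma 2.1(b),(c).

{\bf Step 2. (The regular part).} By (2.20), the $u_i$ converge uniformly to a continuous function $u\ge0$ on $X$, and the $d_{h_i}$ converge to a length metric on $X$. Let $S=\{u=0\}$. By (2.19), $m(S)=0$.

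Let $x\in\supp m\setminus S$. By (2.19), $\hat m(\hat B(1))$ is bounded below at points of $M_i$ close to $x$. Hence $x\in V$, by ($*$). It follows that
\[
V_0:=V\setminus S=\supp m\setminus S,\qquad m(X\setminus V)=0 .
\]
Near points of $V_0$, the metrics $h_i$ are non-collapsed, with bounds on four derivatives of the curvature. The Cheeger--Gromov theorem and (2.20) therefore give a smooth structure on $V_0$, the embeddings $F_i$, and a limit metric $h$. By (2.10), the $v_i$ converge in $C^2_{loc}(V_0)$ to a function $v$.

{\bf Step 3. (The singular points).} Let ${\mathcal B}\subset X$ be the Hausdorff limit of the ${\mathcal B}_i$, and put
\[
S'=S\cap\overline{{\mathcal B}\setminus S}.
\]
Suppose $x_l\in{\mathcal B}\setminus S$ and $u(x_{l+1})<u(x_l)/100$. The unit $\hat d$-balls about finitely many approximating points of ${\mathcal B}_i$ are disjoint, for $i$ large. So (2.13) and (2.19) give
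\begin{equation}\tag{2.21}
\sum_lu(x_l)^{-n}\,m\big(B_{x_l}(u(x_l)/5)\big)\le K(1+\Lambda).
\end{equation}
At a point of $S'$ we may take such a sequence converging to that point. The terms of (2.21) tend to $0$, so $S'\cap V=\emptyset$.

Now let $q\in S\setminus S'$ be an interior point of $\supp m$. Choose $\rho$ with $B_q(\rho)\subset\supp m$ and $B_q(\rho)\cap{\mathcal B}\subset S$. By Proposition 2.2(c), $u\le2d(q,\cdot)$. Let $\rho'=c\rho$, with $c$ small. Let $x\in B_q(\rho'/4)\setminus S$, and $x_i\to x$. For $i$ large, $\hat B_{x_i}(20)$ misses ${\mathcal B}_i$, so $x_i$ lies in a neck.

The part of a neck on which $v\le t$ has diameter at most $Ct$, and necks end only in $N_{10}({\mathcal B}_i)$. So for $i$ large, this neck extends up to the level $v=\rho'$, and down to any prescribed positive level. In the limit, $x$ lies in a subset of $V_0$ which is fibered by $v$ over $(0,\rho')$, with fiber $S^{n-1}/\Gamma$. The fibers shrink to a point of $S$ as $v\to0$. We call this point the vertex of the limit neck.

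Two limit necks are equal or disjoint, and each contains a ball of radius $c\rho'$. Since $X$ is compact, there are only finitely many. As $m(S)=0$, the set $S$ is nowhere dense in $B_q(\rho)$. So each point of $S\cap B_q(\rho'/4)$ is one of the finitely many vertices. Thus $q$ is isolated in $S$. It has a neighborhood consisting of $q$ and the lower parts of the limit necks with vertex $q$.

Along these necks $\hat m(\hat B(1))$ is bounded below, by (2.12). So ($*$) bounds $r^{-n}m(B_y(r))$ from below for $y$ in the necks and $r\le u(y)$. For larger $r$, and for $y=q$, the ball $B_y(r)$ contains a ball of radius $cr$ about a point of a neck at which $u\ge cr$. Hence $q\in V$.

We have shown that $V$ is an orbifold with singular set $V\cap S$. We have also shown that
\begin{equation}\tag{2.22}
V=X\setminus S'\qquad\text{if }\supp m=X .
\end{equation}
Finitely many distinct cones give distinct leaves at a common small level of $v$, and so come from distinct necks of $M_i$. Thus (ii) follows from (2.13), with $\epsilon=\epsilon_0$, and from Theorem 1.3.

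{\bf Step 4. (Tangent cones and convergence).} Fix $q\in V$. The set $V$ does not depend on $\epsilon$, so Steps 2 and 3 apply at $q$ for every $\epsilon\le\epsilon_0$. For a given $\epsilon$, either all small balls $B_q(r)$ are $\delta r$-close to Euclidean balls, or $q$ is the vertex of finitely many limit necks.

In the second case, non-collapse at $q$ and (2.12) bound the orders $|\Gamma|$, independently of $\epsilon$. The upper volume bound in (ii) then bounds the number of necks. The rescaled leaves have curvature $1+O(\epsilon)$ and volume bounded below, so they approach spherical space forms as $\epsilon\to0$. By the definition of $G_\epsilon$, on any fixed range of $\log v$ the metric $h$ is within a factor $1+O(\epsilon)$ of the cone over a leaf. By Proposition 2.2(c), $d$ differs from the limit of the $d_{h_i}$ by $O(\delta r)$ on $B_q(r)$.

Letting $\epsilon\to0$, we see that every tangent cone at $q$ belongs to a finite list of unions of flat cones. The set of tangent cones at a point is connected, so the tangent cone is unique. If $q\in V_0$ for $\epsilon=\epsilon_0$, its unit ball is $\delta$-close to a Euclidean ball. For $\epsilon_0$ small, this forces it to be ${\mathbb R}^n$. This proves (i).

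Suppose finally that (1.3) holds. The limit of the measures $\mu_{g_i}$ has finitely many atoms of mass at least $\delta_0^{n/2}$. Near any other point of $V$, (1.3) and non-collapse bound the curvature of $g_i$. This gives convergence in $C^{1,\alpha}$ and weak $L^{2,p}$. Near an atom $q\in V$, apply (1.3) to the balls $B_y(d(y,q)/2)$. The curvature bound obtained in the limit is $o(d(y,q)^{-2})$. So the blow-ups at $q$ converge to the flat tangent cone in $C^{1,\alpha}$ away from the vertex. The continuous extension then follows from the usual patching of almost flat charts on annuli, cf.\ [An2, \S2.1], [TV1].
\end{proof}

\begin{proof}[Proof of the first part of Theorem 1.2]
If $\nu$ is bounded below, every point of $X$ is non-collapsed. So suppose that $n$ is odd and $\int_0^1\nu(r)\,dr/r=\infty$. We have $m(B_x(2r))\ge\nu(r)r^n$ for all $x$ and $r\le1$. By (2.22), it suffices to show that $S'$ is empty.

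Call a number $\tau$ \emph{clean} if ${\mathcal B}\setminus S$ has no point with $|\log u-\tau|\le50$. If $-200l$ is not clean, it contributes a term at least $c\,\nu(ce^{-200l})$ to (2.21). The sum of these numbers over all large $l$ diverges. So there are clean numbers tending to $-\infty$.

Suppose $S'\ne\emptyset$. Then $\log u$ is unbounded below on ${\mathcal B}\setminus S$. So for any $N$ there are $N$ disjoint intervals below $\max\log u$, each of which has clean endpoints and contains a value of $\log u$ on ${\mathcal B}\setminus S$.

Fix one of these intervals and take $i$ large. Join a corresponding point of ${\mathcal B}_i$ to a point where $u_i$ is maximal. The first point of the path at which $\log u_i$ reaches an endpoint of the interval is outside $N_{20}({\mathcal B}_i)$, so it lies in a neck. The initial point lies in no neck. Hence the path has crossed a boundary leaf of a neck. This leaf lies in $N_{10}({\mathcal B}_i)$ and the endpoints are clean, so $\log u_i$ stays inside the interval on the whole leaf.

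It follows that $M_i$ has at least $N/2$ necks. But the leaves are even-dimensional space forms, so $|\Gamma_T|\le2$. For $N$ large this contradicts (2.13).
\end{proof}

\section{Examples and an Application to 4-Manifolds.}

{\bf \S3.1.} Two examples complete the proof of Theorem 1.2. Constants may now depend on $\nu$. In both examples the total volume can be arranged to lie between $1$ and a constant. Scaling down to unit volume then changes only the constant $c$.

\medskip\noindent
{\bf Horns.} Suppose $\int_0^1\nu(r)\,dr/r<\infty$, with $n\ge3$ arbitrary. Put
\[
\theta(r)=\int_0^1\frac{r\sigma}{r^2+\sigma^2}\,\nu(\sigma)\,\frac{d\sigma}\sigma\qquad(0<r\le1).
\]
Then $c\nu\le\theta\le C$, $|r\theta'|+|r^2\theta''|\le C\theta$, and $\int_0^1\theta(r)\,dr/r<\infty$.

Let $\varrho_i$ be a function on a circle which rises from $1/i$ to $1$ and returns, with slopes $\pm1$. Round its two corners at the scales $1/i$ and $1$ respectively. On $T^n=S^1\times T^{n-2}\times S^1$, with $T^{n-2}$ flat, consider
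\[
g_i=dx^2+\varrho_i^2\big(g_{T^{n-2}}+\theta(\varrho_i)^2d\varphi^2\big).
\]
We have $|R|\le C\varrho_i^{-2}$, and so
\[
\int|R|^{n/2}\le C\int_0^1\theta(r)\,\frac{dr}r .
\]
A ball of radius $r\le\varrho_i(x)$ about a point with first coordinate $x$ has volume at least $c\theta(\varrho_i(x))r^n\ge c\nu(r)r^n$. A ball of larger radius $r\le1$ contains a ball of radius $cr$ about a point where $\varrho_i$ is comparable to $r$. Its volume is therefore at least $c\theta(r)r^n$. So these metrics lie in a class ${\mathcal M}(\Lambda,c\nu)$.

The limit has a point whose link consists of two copies of $T^{n-1}$. The second rational local homology group at this point is non-zero. For an orbifold this group vanishes, because spherical space forms of dimension at least $2$ have $b_1=0$.

\medskip\noindent
{\bf Chains of lens spaces.} Suppose $n$ is even and $\nu(r)\to0$ as $r\to0$. Let the circle act on $Y=S^1\times S^{n-1}$ by the Hopf action on the second factor.

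For small $\sigma$, define an invariant metric $g_\sigma$ on $Y$ as follows. Take two copies of the flat annulus $\{\sigma\le|z|\le1\}\subset{\mathbb C}^{n/2}$. Join their outer boundaries smoothly by a fixed invariant collar. Join their inner boundaries by a second fixed invariant collar, scaled by $\sigma$. We arrange that each collar, before scaling, contains an invariant flat product $D\times S^1$. Here $D$ is a fixed small $(n-1)$-disc, and the circles are orbits. They have length $2$ in the outer collar and length $1$ in the inner one. The metrics $g_\sigma$ satisfy (1.2) and a bound on $\int|R|^{n/2}$, uniformly in $\sigma$.

Choose $\rho_1=1$ and $\rho_{k+1}\le\rho_k/100$, with $\nu(\rho_k)\le2^{-k}$ for $k\ge2$. Put
\[
Y_k=\big(Y,\ \rho_k^2\,g_{\rho_{k+1}/\rho_k}\big)/{\mathbb Z}_{2^k}.
\]
The inner collar of $Y_k$ and the outer collar of $Y_{k+1}$ contain the same product, namely $\rho_{k+1}D$ times a circle of length $2^{-k}\rho_{k+1}$. Join $Y_k$ to $Y_{k+1}$ by taking a connected sum of the two discs, of fixed shape, and multiplying by this circle. Let $M_i$ be the resulting chain $Y_1,\dots,Y_i$.

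The piece $Y_k$ and the $k$-th junction contribute at most $C2^{-k}$ to $\int|R|^{n/2}$. So these integrals are bounded independently of $i$.

Let $x\in Y_k$. If $r\le\rho_k$, then $\vol B_x(r)\ge c2^{-k}r^n\ge c\nu(r)r^n$. Suppose instead that $\rho_{j+1}\le r\le\rho_j$, with $j<k$. The point $x$ is within distance $C\rho_{j+1}$ of $Y_j$. So $B_x(r)$ contains a ball of radius $cr$ about a point of $Y_j$, or else $r\le C\rho_{j+1}$. In the latter case we use $B_x(\rho_{j+1})$ and descending induction on $j$, noting that only the boundedly many pieces of scale comparable to $r$ are involved. In both cases $\vol B_x(r)\ge c2^{-j}r^n\ge c\nu(r)r^n$. So $M_i\in{\mathcal M}(\Lambda,c\nu)$.

The limit is the infinite chain with one point added. Each $Y_k$ contains a two-sided lens space and a loop which meets it once, and misses the corresponding lens spaces of the other pieces. So the limit has infinite first Betti number, and is not homeomorphic to a compact orbifold. This completes the proof of Theorem 1.2.

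\medskip

{\bf \S3.2.} In dimension 4, the Chern--Gauss--Bonnet formula bounds $\int|R|^2$ by $C\big(|\chi(M)|+\int(|W|^2+s^2)\big)$. Here $W$ is the Weyl curvature and $s$ is the scalar curvature. Theorems 1.1 and 1.3 therefore give the following.

\begin{corollary}
Let $g$ be a unit volume metric on a closed 4-manifold $M$, with $\int(|W|^2+s^2)\le\Lambda$. Then
\[
\vol B_x(r)\le C\big(1+\Lambda+|\chi(M)|\big)r^4\qquad\text{for all }x\text{ and }r .
\]
Every compact measured Gromov--Hausdorff limit of such metrics on $M$ is an orbifold outside a closed set of measure zero.
\end{corollary}

This applies to Bach-flat Yamabe metrics with bounded Weyl energy and $s\ge-s_0$. It gives partial information on the problem raised in [An2, Remark 3.10], where the scalar curvature is not positive and collapse may occur.

\end{document}
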